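# Universality of the true self-repelling motion for walks with finite-range self-interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider walks on ℤ repelled by their past visits to edges within a finite distance. For these walks the local time is not in general Markov in space, so the classical Ray–Knight method does not apply. Under a diagonal dominance condition we prove that the walk is recurrent and that, on the scale $n^{2/3}$, it converges to the true self-repelling motion of Tóth and Werner. For next-to-nearest-edge interactions this proves the conjecture of Erschler, Tóth and Werner in the whole conjectured range $-b/3<a<b$. The main tool is an approximate Ray–Knight theorem, obtained from an entropy balance in the space variable.

## 1. Introduction

Raimond and Schapira [RS], following Norris, Rogers and Williams [NRW], study a Brownian motion whose drift depends on its local time at its present position. Their main tool is a Ray–Knight theorem: at suitable stopping times, the local time is a Markov process in space. The same tool underlies the theory of cookie walks and self-repelling walks on ℤ. It is lost as soon as the walker sees one edge further. This leaves the question whether the anomalous scaling limits found in this way are universal.

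Call $\{x,x+1\}$ *edge $x$*. For a nearest-neighbour walk with $X_0=0$, let $L_t(x)$ be the number of crossings of edge $x$ up to time $t$, and let $\eta_t(x)=L_t(x)-L_t(x-1)$. Let $\alpha:\mathbb Z\to\mathbb R$ be even and supported in $[-r,r]$, where $r\ge1$. The walk of Erschler, Tóth and Werner [ETW1] is defined by
$$P(X_{t+1}=X_t\pm1\mid\mathcal F_t)=\frac{e^{\mp D_t}}{e^{D_t}+e^{-D_t}},\qquad D_t=\sum_y\alpha(y-X_t)\,\eta_t(y).$$
We assume
$$\kappa:=\alpha(0)-\sum_{x\ne0}|\alpha(x)|>0.\tag{1}$$
Let $\zeta$ be the stationary integer-valued Gibbs sequence (Section 2.2) with energy
$$H(\xi)=2\sum_{x,y}\alpha(x-y)\xi(x)\xi(y),$$
and put $\sigma^2=\lim_n n^{-1}\operatorname{Var}(2\zeta_1+\dots+2\zeta_n)\in(0,\infty)$.

**Theorem 1.** *Assume (1). Almost surely the walk visits every site infinitely often. Moreover,*
$$\big((\sigma/n)^{2/3}X_{\lfloor nt\rfloor}\big)_{t\ge0}$$
*converges in law, locally uniformly in $t$, to the true self-repelling motion of* [TW].

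The main family in [ETW1] gives weight $b>0$ to the two adjacent edges and weight $a$ to the next two. This means $\alpha(0)=a+b$ and $\alpha(\pm1)=a$, and (1) becomes $-b/3<a<b$. That is exactly the range in which this scaling limit is conjectured in [ETW1, §2.1].

**Previous results.**

- For the *bond model*, where $\alpha$ is supported at $0$, Tóth [T] proved a Ray–Knight theorem and found the exponent $2/3$. Tóth and Werner [TW] constructed the limit. Theorem 1 for this model is due to Kosygina and Peterson [KP, Theorem 1]; their $2\sigma$ is our $\sigma$. We use their theorem in our last step.
- The related walks treated in [TV] and [KMMP] also have Markov local times.
- For $a\neq0$, [ETW1] found a stationary Gibbs measure for the environment seen from the walker. In [ETW2], $a=-b/3$ was identified as the threshold below which the walk can get stuck. To my knowledge, neither recurrence nor the exponent $2/3$ was known for any $a\ne0$.
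- For the continuous analogue, started in stationarity, [TTV] bounds the mean square displacement between $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms.

Theorem 1 does not cover the endpoints $a=-b/3$ and $a=b$; the latter is the site-repulsion walk of [APP]. For $r\geq2$, condition (1) is stronger than positive definiteness.

**Outline.** Section 3 shows that, from any initial profile with moderate gradients, the profile at an inverse local time has Gibbs increments wherever it is well above the initial profile. Section 4 shows that the two profiles do not stick together where the walker has to cross. Section 5 deduces Theorem 1.

Weighted entropy balances go back to Holley and Stroock [HS]. The duality in Section 5 is that of Siegmund [S]. The idea of controlling the path by the points where profiles merge is from [KP].

Constants $c,C>0$ depend only on $\alpha$. We omit harmless integer parts, and "w.h.p." means with probability tending to one.

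## 2. Preliminaries

### 2.1 Spins

Let $\varepsilon_t=X_t-X_{t-1}$, with $\varepsilon_0=1$, and let $e_x$ be the indicator of $x$. Define the *spins*
$$\xi_t=\tfrac12(\eta_t+\varepsilon_te_{X_t}).$$
If the walker goes straight on, $\xi$ does not change. If it turns back at $x$, then $\xi$ becomes $\xi'=\xi-\varepsilon_te_x$. Since $H(\xi')-H(\xi)=-2\varepsilon_tD_t$, the probability of turning is
$$\frac{e^{-H(\xi')}}{e^{-H(\xi)}+e^{-H(\xi')}}.\tag{2}$$
The spins are integers, except at the origin. Since we will restart the walk at stopping times, we allow any initial state $(L_0,X_0,\varepsilon_0)$ with this property and with $L_0$ finitely supported. Summing gradients gives
$$L_t(x)-L_0(x)=\lambda_x(\xi_t)-\varepsilon_t1_{X_t\le x},\qquad \lambda_x(\xi):=2\sum_{y\le x}(\xi-\xi_0)(y)+\varepsilon_01_{X_0\le x}.\tag{3}$$

### 2.2 The Gibbs measure

**Lemma 2.** *Let $\Lambda$ be a finite interval and $2\le m\le\infty$. Let $\nu\propto e^{-H}$ be the law of integer spins on $\Lambda$ bounded by $m$, with fixed boundary spins bounded by $M\le m$.*

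*(a) For $x\in\Lambda$, $\ \log\nu(e^{|\xi(x)|})\le C+Me^{-c\operatorname{dist}(x,\Lambda^c)}$.*

*(b) Let $m<\infty$ and fix the left boundary spins. The Markov kernel from the $r$ right boundary spins to the leftmost spin of $\Lambda$ has the form $(1-\delta)\pi+\delta K$. Here $\pi$ is a fixed law, $K$ is a Markov kernel, and $\delta\le Ce^{-c|\Lambda|/\log m}$.*

*(c) If $m<\infty$ and $\xi^*$ maximizes $\nu$, then for every function $g$,*
$$\sum_\xi\nu(\xi)\big(g(\xi)-g(\xi^*)\big)^2\le m^{C|\Lambda|}\sum_{x\in\Lambda}\sum_\xi\big(\nu(\xi)\wedge\nu(\xi-e_x)\big)\big(g(\xi)-g(\xi-e_x)\big)^2.$$

*Proof.* (a) Put $w_y=|\alpha(y)|/\alpha(0)$ for $y\ne0$, so that $\sum w_y<1$. Given the other spins, $\xi(x)$ is a truncated discrete Gaussian whose centre has modulus at most $\sum w_y|\xi(x+y)|\le m$. By Hölder's inequality, $a_x=\log\nu(e^{|\xi(x)|})$ satisfies $a_x\le C+\sum w_ya_{x+y}$. Iterate this inequality.

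(b) Consider $r$ consecutive spins at distance at least $C\log m$ from both ends. By (a), their neighbours are bounded by a constant with probability at least $1/2$. Hence these $r$ spins all vanish with probability at least $c$, whatever the boundary spins are. By the Markov property, the kernel in (b) factors through $\lfloor c|\Lambda|/\log m\rfloor$ kernels between such blocks, each of which dominates $c$ times a fixed point mass.

(c) From any $\xi$, make unit moves that decrease $H$ until a local minimum $\xi'$ is reached. Put $v=\xi^*-\xi'$ and $a_x=v(x)\,\partial_xH(\xi')$. Local minimality gives $a_x\ge-C|v(x)|$. Also
$$0\ge H(\xi^*)-H(\xi')\ge\sum_x a_x+2\kappa\|v\|_2^2.$$
Therefore $\|v\|_2^2+\sum|a_x|\le C|\Lambda|$, and $H\le H(\xi')+C|\Lambda|$ along any coordinatewise monotone path from $\xi'$ to $\xi^*$. So $\xi$ is joined to $\xi^*$ by a self-avoiding path on which $\nu\ge e^{-C|\Lambda|}\nu(\xi)$. Apply Cauchy–Schwarz along these paths. Their number and their lengths are at most $(2m+1)^{|\Lambda|}$. ∎

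We can write
$$H(\xi)=2\sum_x\Big[\kappa\,\xi(x)^2+\sum_{j=1}^r|\alpha(j)|\big(\xi(x)+\operatorname{sgn}(\alpha(j))\,\xi(x-j)\big)^2\Big].$$
So the $r$-th power of the transfer matrix has a bounded, strictly positive kernel with respect to the finite measure $e^{-2\kappa\|u\|_2^2}$ on $\mathbb Z^r$. By the Perron–Frobenius–Jentzsch theorem, the finite-volume measures with $m=\infty$ and zero boundary spins converge to a stationary Markov chain $\zeta$ of order $r$. We call it the *Gibbs chain* and write $p$ for its kernel. Its law is invariant under sign change and under reflection of ℤ.

The *state* of the chain at $y$ is $(\zeta_{y-r+1},\dots,\zeta_y)$. We say that it *renews* at $y$ if this state is zero. Let $S$ denote the partial sums of $2\zeta$. We use three facts.

**(G1)** From a state with entries bounded by $M$, Lemma 2(a) gives $Ee^{|\zeta_y|}\le C\exp(Me^{-cy})$. This is a geometric drift condition [MT, Chapter 15]. Hence the first renewal time has tail at most $Ce^{2M-ct}$, and so does the first common renewal time of two independent copies. In particular the chain mixes exponentially fast.

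**(G2)** The *cycles* between successive renewals are i.i.d. Their sums are symmetric, with finite nonzero variance. Thus $S$ satisfies Donsker's theorem with variance $\sigma^2$.

**(G3)** Call $f$ *$n$-regular* on an interval if $|f(y)-f(y')|\le(\log n)^3|y-y'|^{1/2}$ there. In stationarity, $S$ is w.h.p. $n$-regular on an interval of length $5n$. Indeed, w.h.p. all spins and cycle lengths there are at most $C\log n$, and Hoeffding's inequality applies to the truncated cycle sums.

**Lemma 3.** *Let $n$ be large, $(\log n)^2\le M\le\sqrt n$ and $n/4\le n'\le n$. Start the chain from a state bounded by $M$, with $S_0=0$. With probability at least $\exp(-(\log n)^8)$, it renews at $n'$ and*
$$S_j\ge2(\log n)^3\sqrt j-M^4\qquad(0\le j\le n').$$

*Proof.* With probability at least $1/2$, the chain renews within $CM$ steps with all spins bounded by $2M$.

Starting from a renewal, call a segment of length $k$ successful if $S$ never falls more than $\sqrt k$ below its initial value, gains at least $\sqrt k$, and ends with a renewal. By (G1) and (G2), this has probability at least $c$ for all $k\ge k_0$.

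Put $q=\lceil100(\log n)^6\rceil$. In stage $i=0,1,\dots$, use $q$ segments of length $4^ik_0$. Merge the incomplete segment ending at $n'$ with the one before it. There are $O((\log n)^7)$ segments, so all succeed with the required probability.

Suppose they do. During stage $i\ge1$, the time since the first renewal is at most $2q4^ik_0$, and the gain since then is at least $q2^i\sqrt{k_0}/3$. The term $M^4$ covers stage $0$ and the initial steps. ∎

### 2.3 Walls and large gradients

A *walled walk* starts in a finite interval $V$ and follows (2) at the sites of $V$. All but finitely many sites outside $V$ are initially *armed*. An armed site turns the walker back on its first arrival and then becomes unarmed. At an unarmed site outside $V$ the walker goes straight on.

So the walker always returns to $V$, and each spin outside $V$ changes at most once. At every site $x$, the rule reads only the walker's direction and the spins in $[x-r,x+r]$.

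**Lemma 4.** *Let $\beta(x)=B+\operatorname{dist}(x,I)$, where $I$ is an interval and $B$ is large. If $|\xi_t|\le\beta$ everywhere and $X_t=x\in V$, the conditional probability that $|\xi_{t+1}(x)|>\beta(x)$ is at most $e^{-\kappa\beta(x)}$.*

*Proof.* Such a turn raises $H$ by at least $4\alpha(0)(\beta(x)-1)-4(\alpha(0)-\kappa)(\beta(x)+r)\ge\kappa\beta(x)$. ∎

## 3. An approximate Ray–Knight theorem

Put $\Gamma=\Gamma(m)=\exp((\log m)^4)$.

**Theorem 5.** *Let $m$ be a large integer and $1\le n,j_0\le e^{\sqrt m}$. Let $I=[x_0,x_0+n]$ satisfy $I\setminus\{x_0\}\subset V$. Run a walled walk from a deterministic state with $|\xi_0(x)|\le m/4+\operatorname{dist}(x,I)$. Let $\tau$ be the time of the $j_0$-th crossing of edge $x_0$, and put $Z=L_\tau-L_0$ (with $L_\tau=L_0$ if $\tau=\infty$). On an extended probability space there is a stationary Gibbs chain $\zeta$ with the following properties.*

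*(i) It is independent of $(L_\tau(x))_{x\le x_0}$. For $y\ge x_0$, it is Markov with kernel $p$ in the filtration $\mathcal G_y$ generated by $(L_\tau(x),\zeta_x)_{x\le y}$.*

*(ii) With probability at least $1-e^{-cm}$, we have $\tau<\infty$,*
$$|\xi_t(x)|\le m/2+\operatorname{dist}(x,I)\qquad(t\le\tau,\ x\in\mathbb Z),\tag{4}$$
*and*
$$L_\tau(y+1)-L_\tau(y)=2\zeta_{y+1}$$
*for every $y\in I$ with $Z(y)\ge\Gamma$ and $\operatorname{dist}(y,\{0,x_0,x_0+n\})\ge\Gamma$.*

By symmetry, the mirror statement holds to the left of an edge.

### Step 1. Truncation

Let $\beta(x)$ be the right side of (4). Until $\tau$ or the first violation of (4), summing gradients from $x_0$ bounds the number of visits to $x$ by $Ce^{2\sqrt m}\beta(x)^2$. By Lemma 4, a violation has probability at most $e^{-cm}$. Without a violation, the number of steps in $V$ before $\tau$ is bounded, so $\tau<\infty$.

The *truncated walk* suppresses every turn that would give $|\xi(x)|>m+\operatorname{dist}(x,I)$. It agrees with the walled walk up to time $\tau$ with probability at least $1-e^{-cm}$.

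It also crosses every edge touching $V$ infinitely often. Otherwise some site of $V$ would be visited infinitely often, eventually always with a turn in the same direction, and its spin would diverge. In Steps 2–4 we run the truncated walk forever.

### Step 2. Two identities

Let $\mu_x^\pm(\xi)$ be the probability that at some time the walker crosses edge $x$ in direction $\pm$ and the spins just after this step are $\xi$. We use the same symbol for marginals. *Window $b$* means the marginal on $\xi_{\le b}=(\xi(y))_{y\le b}$.

By (3), a right crossing with $\lambda_x=j$ is the $j$-th crossing of edge $x$, and a left crossing with $\lambda_x=j$ is the $(j+1)$-th. So $\mu^\pm_x(\lambda_x=j)\le1$. The spins $\xi_{\le x}$ are frozen while the walker is to the right of $x$, and the walker always returns. Therefore
$$\mu_x^+=\mu_x^-\quad\text{in window }x,\text{ on }\{\lambda_x\ge1\}.\tag{5}$$

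Fix $j_*\ge\Gamma/4$ and $x_*$ such that $J=[x_*-\Gamma/4,x_*+\Gamma/4]\subset I\setminus\{0,x_0\}$. Let $\nu$ be the law of the Gibbs chain on $J$, conditioned to be bounded by $m$ there. It is Markov of order $r$, and its conditional laws on interior intervals are those of Lemma 2. In $\nu(\xi_{\le b})$ we ignore the spins outside $J$. In Steps 2–4, $x$ is within $\Gamma/6$ of $x_*$, and $\lambda_x$ is within $\Gamma/6$ of $j_*$.

Apply (2) at site $x+1$ and write $e=e_{x+1}$. In any window $b\in J$ with $b>x+r$ we get
$$\mu^+_{x+1}(\xi)=\nu(\xi)G(\xi),\qquad\mu^-_x(\xi-e)=\nu(\xi-e)G(\xi),\tag{6}$$
where
$$G(\xi)=\frac{\mu_x^+(\xi)+\mu^-_{x+1}(\xi-e)}{\nu(\xi)+\nu(\xi-e)}.$$

Let $Q_x\mu$ be the measure that agrees with $\mu$ in window $x$ and continues to the right according to $\nu$. For a fixed $\omega=\xi_{\le x}$, define
$$d_b(\mu,\mu')^2=\sum\big(\sqrt\mu-\sqrt{\mu'}\big)^2,\qquad\mathcal E^\pm_{x,b}(\omega)=\sum\mu_x^\pm\log\frac{\mu_x^\pm}{Q_x\mu_x^\pm},$$
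where both sums run over the extensions of $\omega$ to window $b$. Take $k=\lceil(\log m)^2\rceil$ and define three functions of $\omega$:
$$\mathcal E_x=\mathcal E^+_{x,x+k}+\mathcal E^-_{x,x+k},\qquad\gamma_x=\sum_\pm d_{x+k}(\mu^\pm_x,\mu^\pm_{x+1})^2,\qquad u_x=d_{x+1}(\mu_x^+,Q_x\mu_x^+)^2.$$
Under $\nu(\cdot\mid\omega)$, each admissible extension by $k$ spins has probability at least $e^{-Ckm^2}$. Since $t\log t-t+1\le C(1+\log^+t)(\sqrt t-1)^2$, it follows that
$$\mathcal E_x\le Ckm^2\sum_\pm d_{x+k}(\mu_x^\pm,Q_x\mu_x^\pm)^2.\tag{7}$$

We will prove
$$\sum_{\omega:\ \lambda_{x_*}(\omega)=j_*}\mathcal E_{x_*}(\omega)\le e^{-4m}.\tag{8}$$
Put
$$\varphi(x,j)=\exp\big(-(|x-x_*|+|j-j_*|)/\sqrt\Gamma\big)\,1_{|x-x_*|+|j-j_*|\le\Gamma/8},$$
$$\langle g\rangle=\sum_x\sum_\omega\varphi(x,\lambda_x(\omega))\,g_x(\omega).$$
Extending $\omega$ by at most $k$ spins moves $(x,\lambda_x)$ by at most $Ckm$. Such a move multiplies $\varphi$ by $1+O(km/\sqrt\Gamma)$, except near the cutoff, where $\varphi\le e^{-\sqrt\Gamma/9}$. Each of $\mathcal E_x,\gamma_x,u_x$ has sum at most $\Gamma$ over any level set of $\lambda_x$. So the cutoff contributes at most $\vartheta=e^{-\sqrt\Gamma/10}$ to each estimate below.

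### Step 3. Entropy balance

Let $F_{x,b}=\mathcal E^+_{x,b}-\mathcal E^-_{x,b}$. By (5),
$$F_{x,b}(\omega)=\sum\Big[\mu_x^+\log\frac{\mu_x^+}{\nu}-\mu_x^-\log\frac{\mu_x^-}{\nu}\Big].$$
Take $b=x+k$ and let $\omega'$ run over the extensions of $\omega$ by one spin. Then (6) gives
$$F_{x,b}(\omega)-\sum_{\omega'}F_{x+1,b}(\omega')=\sum\Big[\mu_x^+\log\frac{\mu_x^+}{\mu^+_{x+1}}+\mu^-_{x+1}\log\frac{\mu^-_{x+1}}{\mu_x^-}\Big]\ge\gamma_x(\omega).$$
The inequality holds because relative entropy dominates squared Hellinger distance, and the incoming and outgoing total masses agree.

Multiply by $\varphi$, sum, and shift the index in the second term. This gives
$$\langle\gamma\rangle\le\langle A^+-A^-\rangle+Ckm\,\Gamma^{-1/2}\langle\mathcal E\rangle+\vartheta,\qquad A_x^\pm:=\mathcal E^\pm_{x,x+k}-\mathcal E^\pm_{x,x+k-1}.$$
By the chain rule, $A_x^\pm$ is the entropy of $\mu_x^\pm$ relative to $Q_{x+k-1}\mu_x^\pm$ in window $x+k$. In particular $0\le A_x^\pm\le\mathcal E_x$.

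An excursion to the left of edge $x$ maps $\mu_x^-$ on $\{\lambda_x=j\}$ to $\mu_x^+$ on $\{\lambda_x=j+2\}$. Its kernel changes only $\xi_{\le x}$ and reads only $\xi_{\le x+r}$, so it commutes with $Q_{x+k-1}$. Relative entropy decreases under a Markov kernel. Hence
$$\sum_{\lambda_x=j+2}A_x^+\le\sum_{\lambda_x=j}A_x^-.$$
Since $\varphi$ varies slowly in $j$, we conclude that
$$\langle\gamma\rangle\le Ckm\,\Gamma^{-1/2}\langle\mathcal E\rangle+2\vartheta.\tag{9}$$

### Step 4. The reverse inequality

Fix $\omega=\xi_{\le x}$ and $b=x+k$, and restrict all measures to the extensions of $\omega$. Let $\bar\gamma$ and $\bar u$ be the sums of $\gamma_i(\omega')$ and of $u_i(\omega')$ over $x\le i<b$ and over the extensions $\omega'$ of $\omega$ to window $i$.

By (5), $\mu_b^+$ and $\mu_b^-$ have a common marginal $\mu$ in window $b$. Taking marginals decreases Hellinger distance, so
$$d_b(\mu_i^\pm,\mu)^2\le k\bar\gamma\qquad(x\le i\le b).\tag{10}$$
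For any measure $\mu'$, the triangle inequality gives $d_b(\mu',Q_x\mu')\le\sum_{i=x}^{b-1}d_{i+1}(\mu',Q_i\mu')$. Each $Q_i$ is a contraction, so (10) implies
$$d_b(\mu_x^\pm,Q_x\mu_x^\pm)^2\le Ck^3(\bar u+\bar\gamma).\tag{11}$$

Let $g=\sqrt{\mu/\nu}$ and $\Lambda=(x,b-r]$. For $i\in\Lambda$, identity (6) says that $\mu_i^+/\nu$ at $\xi$ equals $\mu_{i-1}^-/\nu$ at $\xi-e_i$. Together with (10), this gives
$$\sum_\xi\big(\nu(\xi)\wedge\nu(\xi-e_i)\big)\big(g(\xi)-g(\xi-e_i)\big)^2\le4k\bar\gamma.$$
Apply Lemma 2(c) on $\Lambda$ for each value of the last $r$ spins of the window. We obtain a function $\tilde g\ge0$ of those $r$ spins such that $\rho=\tilde g^2\nu$ satisfies $d_b(\mu,\rho)^2\le m^{Ck}\bar\gamma$.

The measures $\rho$ and $Q_x\rho$ have equal mass. Under both, the conditional law on $\Lambda$ given the last $r$ spins is the Gibbs law. By Lemma 2(b) and the convexity of squared Hellinger distance,
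$$d_{x+1}(\rho,Q_x\rho)^2\le Cm^{-c}\,d_b(\rho,Q_x\rho)^2.$$
Replacing $\rho$ by $\mu_x^+$ and using (10) and (11), we get
$$u_x(\omega)\le Ck^3m^{-c}\,\bar u+m^{Ck}\bar\gamma.$$
Summing with the weight $\varphi$ gives $\langle u\rangle\le Ck^4m^{-c}\langle u\rangle+m^{Ck}\langle\gamma\rangle+\vartheta$. For large $m$ the first term on the right is absorbed. Then (7) and (11) yield
$$\langle\mathcal E\rangle\le m^{Ck}\big(\langle\gamma\rangle+\vartheta\big).\tag{12}$$
Since $m^{Ck}=\Gamma^{o(1)}$, inequalities (9) and (12) give $\langle\mathcal E\rangle\le\Gamma\vartheta$. As $\varphi(x_*,j_*)=1$, this proves (8).

### Step 5. The profile at time $\tau$

Call $y\in I$ *free* if all of the following hold:

- $\operatorname{dist}(y,\{0,x_0,x_0+n\})\ge\Gamma/2$;
- $\Gamma/2\le Z(y-r)\le e^{2\sqrt m}$;
- the state of $\xi_\tau$ at $y$ is bounded by $m/2$.

This is determined by $(L_\tau(x))_{x\le y}$. Since $X_\tau$ and $\varepsilon_\tau$ are deterministic, these local times carry the same information as the spins of $\xi_\tau$ up to $y$.

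For the truncated walk, decompose at the last crossing of edge $y-r$ before $\tau$. The law of $\xi_\tau$ on $\{Z(y-r)=j+1\}$ is the image of $\mu^-_{y-r}$ on $\{\lambda_{y-r}=j\}$ under a sub-Markov kernel. This kernel runs the walk until $\tau$, and kills it if $\tau$ has already occurred or if it recrosses edge $y-r$.

The kernel changes only $\xi_{\le y-r}$ and reads only $\xi_{\le y}$, so it commutes with $Q_y$. By (8) and Pinsker's inequality, applying $Q_y$ changes the image measure by at most $Ce^{-2m}$ in $\ell^1$, in window $y+1$.

By (G1), from a state bounded by $m/2$, the one-step kernel of $\nu$ is within $C\Gamma e^{-m/2}$ of $p$. Summing over $j$ gives
$$E\Big[1_{y\text{ free}}\,\big\|P\big(\xi_\tau(y+1)\in\cdot\mid L_\tau(x),\,x\le y\big)-p(\cdot\mid\text{state of }\xi_\tau\text{ at }y)\big\|_1\Big]\le e^{-cm}.\tag{13}$$
The left side is 2-Lipschitz in the law of $L_\tau$ for the $\ell^1$ norm. By Step 1, (13) also holds without truncation.

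### Step 6. The coupling

Sample $\zeta_{\le x_0}$ independently from the stationary law. For $y\ge x_0$, given the construction up to $y$, maximally couple $\xi_\tau(y+1)$ with a variable $\xi'$ of law $p(\cdot\mid\text{state of }\xi_\tau\text{ at }y)$. If the states of $\zeta$ and $\xi_\tau$ at $y$ agree, put $\zeta_{y+1}=\xi'$. Otherwise extend $\zeta$ by an independent step of $p$. This gives (i).

By (13), outside an event of probability $e^{-cm}$, we have $\xi'=\xi_\tau(y+1)$ at every free $y$. By (G1), outside another such event, the two states meet within every run of $m^2$ free sites. They then agree for the rest of the run.

If (4) holds and $y$ is as in (ii), all sites of $[y-m^2,y]$ are free. Since $\eta_\tau(y+1)=2\xi_\tau(y+1)$, this proves (ii). ∎

## 4. Profiles do not stick together

Theorem 5 says nothing about sites where $Z<\Gamma$. We must exclude the possibility that the walker crosses a long interval while adding almost no local time to it.

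From now on $N\to\infty$, $m=\lceil(\log N)^3\rceil$ and $\Gamma=\Gamma(m)$. We use the walled walk with $V=[-N^2,N^2]$ and all outside sites armed, started at the origin with $L_0=0$. It agrees with the original walk up to time $N^2$.

For $z=(x,h)\in\mathbb R\times(0,\infty)$, put
$$\tau_z=\min\{t:L_t(\lfloor xN\rfloor)\ge h\sigma\sqrt N\}.$$

**Setting.** Either $s=0$ and $w=0$, or $s=\tau_{(w,h_1)}$ for a fixed point $(w,h_1)$. Fix $x\in\mathbb R$ and $h\ge0$. Let $\tau$ be the first time after $s$ at which the walker crosses edge $\lfloor xN\rfloor$ and this edge has local time at least $h\sigma\sqrt N$. Put $Z=L_\tau-L_s$.

By Lemma 4, w.h.p. $|\xi_t|\le m/4$ for all $t\le N^8$. On this event $\tau\le N^8$: until $\tau$ the local times in $V$ are $O(N^3)$, so the walker makes $O(N^5)$ steps in $V$ and $O(N^6)$ steps outside.

We may therefore apply Theorem 5 conditionally on $\mathcal F_s$, on an interval of length $N^{3/2}$. It gives a Gibbs chain $\zeta$, independent of $\mathcal F_s$, with partial sums $S$. On the exceptional event we let $\zeta$ be an independent chain.

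Put $n=\Gamma^2$. A *cell* is an interval $[a,a+5n]\subset V\setminus\{0\}$.

**Lemma 6.** *Suppose the walker is at the right end of a cell, all spins are bounded by $m$, and the profile is $n$-regular on the edges of the cell. With probability at least $p_1=\exp(-(\log N)^{o(1)})$, the walker adds $4\Gamma$ to the local time of some edge of the cell before reaching its left end.*

*Proof.* Let $m'=\lceil(\log n)^9\rceil$, $\Gamma'=\Gamma(m')$ and $g=\Gamma'^2$. Then $g=(\log N)^{o(1)}$. Put $x_0=a+2n$. Modify the walk by replacing $V$ with $V\cap(x_0,\infty)$ and arming all sites $\le x_0$.

Theorem 5 applies to the modified walk with parameter $m'$, $I=[x_0,x_0+n]$ and $j_0=2g$. Indeed, the spins are at most $m'/4$ in the interior of the cell, and at most $m\le\operatorname{dist}(\cdot,I)$ elsewhere. Let $Z'$ be the local time gained.

On the event in Theorem 5(ii), at $y_0=x_0+\Gamma'$ we have $Z'(y_0)\ge2g-Cm'\Gamma'\ge g$. Apply Lemma 3 to the coupled chain from $y_0$, with $M=m'$ and $n'=n/2$. The two events occur together with probability at least
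$$\tfrac12e^{-(\log n)^8}-e^{-cm'}\ge\tfrac14e^{-(\log n)^8}.$$
When they do, regularity and induction on $j\le n/2$ give
$$Z'(y_0+j)\ge g-m'^4+(\log n)^3\sqrt j\ge\Gamma'.$$
For $j=n/2$ the gain exceeds $4\Gamma$.

Such a path makes $g^2$ forced decisions in the new wall, all within distance $g$ of $x_0$. By (4), each has probability at least $e^{-Cg}$ under rule (2). Undoing the modification therefore costs a factor of at most $e^{Cg^3}$. ∎

**Proposition 7.** *Let $x<u<v<w$, with $0\notin[u,v]$. Let $A$ be either $\{L_s=0\text{ on }[uN,vN]\}$ or $\{L_s\ge\Gamma\text{ on }[uN,vN]\}$. Put $W=S-L_s$. For every $\delta>0$, outside an event of probability $o(1)$, on $A$ we have*
$$Z(y')\ge W(y')-W(y)-\delta\sqrt N\qquad(uN\le y\le y'\le vN).$$

*Proof.* In the first case let $\zeta^0\equiv0$. In the second case, the mirror image of Theorem 5, applied between times $0$ and $s$, gives a stationary Gibbs chain $\zeta^0$. In both cases the partial sums $S^0$ of $2\zeta^0$ have the same increments as $L_s$ on $[uN,vN]$, on $A$ and up to an event of probability $o(1)$.

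We may therefore replace $W$ by $S-S^0$. We include $\mathcal F_s$ and the whole of $\zeta^0$ in every $\mathcal G_y$. The statements below about $Z$ hold on $A$, up to events of probability $o(1)$.

*Good blocks.* Divide $[uN,vN]$ into blocks of length $\ell=\exp((\log N)^{1/10})$. Call a block *good* if:

- $S^0$ is $\ell$-regular on it;
- $\zeta^0$ renews at its right end;
- its first half contains $\sqrt\ell$ disjoint cells on which $S^0$ is $n$-regular.

This depends only on $\zeta^0$ in the block, and by (G3) it has probability at least $c$. By exponential mixing, w.h.p. every subinterval of length $N^{1/10}$ contains $N^{1/20}$ good blocks.

The walker crosses $[uN,vN]$ from right to left during $[s,\tau]$. Apply Lemma 6 at its first arrival at each regular cell. Since $N(1-p_1)^{\sqrt\ell}\to0$, every good block has a site in its first half with $Z\ge4\Gamma$.

*Tests.* In a block $B$, let $y_B$ be the first such site, or the midpoint if there is none. It is a $\mathcal G$-stopping time. Consider the event of Lemma 3 for $\zeta$ from $y_B$ to the right end of $B$, with $\ell$ in place of $n$ and $M=m$. Its conditional probability is at least $p_2=\exp(-(\log N)^{4/5})$.

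Using an independent uniform variable, shrink this event so that its conditional probability is exactly $p_2$. Call the result *success of the test* in $B$. Here we neglect the possibility that some $|\zeta_y|$ exceeds $m$; this changes the laws below by $o(1)$ in total variation.

If the test succeeds in a good block, both chains renew at its right end. Also $Z\ge3\Gamma$ there, by Theorem 5(ii) and the induction used in Lemma 6.

*A scan.* Move from left to right, alternating *waiting* and *active* periods and starting with a waiting period. While waiting, test each new good block. At the right end of the first successful one, an active period begins. It ends at the first common renewal of $\zeta$ and $\zeta^0$ at which $W$ is strictly below its value at the start of the period.

W.h.p. all spins of both chains are at most $m$, and common renewals are at most $m$ apart. Then during an active period $W$ never falls more than $4m^2\le\Gamma$ below its starting value. Hence $Z$ stays above $\Gamma$ and has the same increments as $W$ throughout the period. Also, w.h.p. each waiting period has length at most $2N^{1/10}$, since $N(1-p_2)^{N^{1/20}}\to0$.

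*The scan does not anticipate either chain.* For $\zeta$, this follows from Theorem 5(i).

For $\zeta^0$, record only the outcomes of the tests and the values of $\zeta$ in active periods. Given the whole of $\zeta^0$, the tests are independent $p_2$-coins, and in each active period $\zeta$ is a fresh chain started from zero. So the conditional law of the record up to $y$ depends only on $\zeta^0_{\le y}$. Thus $\zeta^0$ keeps its Markov kernel in the filtration generated by itself and the record. This is why we made the success probability exactly $p_2$.

It follows that, for either chain, the waiting set is a predictably selected union of its cycles, apart from the two incomplete end cycles. By (G2) and Doob's inequality, the partial sums of each chain over the waiting set are uniformly $O(\sqrt N)$ in probability. They are $o(\sqrt N)$ if the waiting set has size $o(N)$ in probability.

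*Conclusion.* Let $\widetilde W(y)$ be the sum of the active increments of $W$ up to $y$. It is uniformly $O(\sqrt N)$ in probability. Each completed active period contributes at most $-1$, so there are $O(\sqrt N)$ periods. The waiting set thus has size $O(N^{3/5})$, and
$$\max_y|W(y)-W(uN)-\widetilde W(y)|=o(\sqrt N)\quad\text{in probability}.$$
The values of $\widetilde W$ at the starts of successive active periods decrease, and within a period $\widetilde W$ is never more than $\Gamma$ below its starting value. Therefore $Z(y')\ge\widetilde W(y')-\widetilde W(y)-\Gamma$ for $y\le y'$, whether $y'$ is active or waiting. ∎

## 5. The scaling limit

Let $f\ge0$ be continuous with compact support, and let $w,x,h$ be as in the Setting. Take an independent two-sided Brownian motion $B$ with $B(x)=h\vee f(x)$. For $y\ge x$ consider
$$B(y)+\sup_{x\le t\le y\wedge w}\big(f(t)-B(t)\big)^+,\qquad\sup\emptyset=0.\tag{14}$$
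Let $\rho^+$ be the first $y\ge x\vee w$ at which (14) equals $f(y)$. Define $\hat f$ by (14) on $[x,\rho^+]$, and put $\hat f=f$ to the right of $\rho^+$. Define $\rho^-$, and $\hat f$ to the left of $x$, symmetrically. Thus $\hat f$ is reflected on $f$ between $x$ and $w$, and absorbed by $f$ elsewhere.

Let $f_t^N(y)=L_t(yN)/(\sigma\sqrt N)$, interpolated linearly.

**Proposition 8.** *In the Setting, consider the conditional law given $\mathcal F_s$ of*
$$\Big(f^N_\tau,\ N^{-1}\min_{[s,\tau]}X,\ N^{-1}\max_{[s,\tau]}X\Big).$$
*Its Prokhorov distance from the law of $(\hat f,\rho^-,\rho^+)$ built over $f=f_s^N$ tends to zero in probability. Profiles are compared in the uniform norm.*

*Proof.* We run the argument first for $s=0$ and then for $s=\tau_{(w,h_1)}$.

In the second case, the first case shows that $f_s^N$ and the rescaled range at time $s$ converge jointly, to a profile $f$ and an interval $R$. Here $f>0$ almost everywhere on $R$. Almost surely, near any fixed point, $f$ is either zero or a positive piece of a Brownian path. In the first case $f=0$ and $R=\{0\}$.

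*Reflection.* By Theorem 5, $Z$ has increments $O(m)$. They equal those of $S-L_s$ wherever $Z\ge\Gamma$, apart from $O(\Gamma)$ exceptional sites near $xN$ and $0$. So $f_\tau^N$ is tight on compact subsets of $[x,\infty)$.

Take a joint subsequential limit $(f,R,B,f')$ of the profile and range at time $s$, the rescaled $S$, and $f_\tau^N$. Normalize $B$ so that $B(x)=f'(x)=h\vee f(x)$. Then $f'\ge f$, and $f'-B$ is locally constant on $\{f'>f\}$. By Theorem 5(i) and (G1), $B$ is a Brownian motion in the filtration generated by all of $f$ and by the past of $(B,f')$.

We claim that $f'-B$ is nondecreasing on $[x,w]$. Let $[u,v]\subset(x,w)\setminus\{0\}$ be a rational interval that lies in $\{f>0\}$ or outside $R$. Proposition 7 gives
$$(f'-B)(y')\ge(f-B)(y)\qquad(u\le y\le y'\le v).$$
If $f'>f$ on $[y,y']$, then $f'-B$ is constant there. Otherwise, apply this inequality from the first point of $[y,y']$ where $f'=f$. In both cases $(f'-B)(y')\ge(f'-B)(y)$.

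By continuity, the claim holds outside $R$. It also holds on each component of $\{f'>0\}$, since at each point of this set either $f>0$ or $f'>f$.

Now let $[y,y']\subset R\cap[x,w]$. Let $\chi_\epsilon$ be the indicator of the stretches in $[y,y']$ that start when $f'\ge\epsilon$ and end at the next zero of $f'$. Then
$$f'(y')-f'(y)\ge\int_y^{y'}\chi_\epsilon\,dB-\epsilon.$$
Since $f'>0$ almost everywhere on $R$, the integral tends to $B(y')-B(y)$ in probability as $\epsilon\to0$. This proves the claim.

By Skorokhod's reflection lemma, $f'=\hat f$ on $[x,\rho^+]$. In particular, any joint limit $\rho'\le\infty$ of $N^{-1}\max_{[s,\tau]}X$ satisfies $\rho'\ge\rho^+$.

*Absorption.* Fix $y>x\vee w$ and put
$$K=\sup_{[x,\,x\vee w]}(f-B)^+,\qquad K^*=\sup_{[x\vee w,\,y]}(f-B).$$
Then $\{\rho^+>y\}=\{K^*<K\}$.

Also $P(K^*=K)=0$. Indeed, $f-B$ is locally Brownian near $x\vee w$, so $K^*$ equals the supremum over $[x\vee w+\epsilon,y]$ for some rational $\epsilon>0$. For fixed $\epsilon$, that supremum minus $K$ has a density, because it contains the independent increment of $B$ over $[x\vee w,x\vee w+\epsilon]$. This also shows that $(\hat f,\rho^+)$ is an almost surely continuous function of $(f,B)$.

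Let $\tau'$ be the first crossing of edge $\lfloor yN\rfloor$ after time $s$. Apply the mirror image of the reflection step to $\tau'$, with $(y,0)$ in place of $(x,h)$. To compute the law of the limiting profile, we may drive it by the increments of the same $B$. It then equals $B+K^*$ at $x\vee w$, and it exceeds $h\vee f(x)=B(x)$ at $x$ whenever $K^*>K$.

If the profile at time $\tau'$ exceeds this height, then $\tau<\tau'$. Hence $\liminf P(\tau<\tau')\ge P(K^*>K)$, and so
$$P(\rho'>y)\le P(K^*\le K)=P(\rho^+>y).$$
Thus $\rho'=\rho^+$ almost surely, and $f'=f$ to the right of $\rho^+$.

*Independence.* The right half of the profile and the maximum are therefore asymptotic in probability to the construction (14), applied to $f_s^N$ and the rescaled $S$. By Theorem 5(i), $S$ is independent of the pair consisting of $\mathcal F_s$ and the left half of the profile. This pair determines the minimum. The mirror argument treats the left half and completes the proof. ∎

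Since $t=\sum_xL_t(x)$, the time $\tau_z/(\sigma N^{3/2})$ converges jointly to the area under the limiting profile. In particular the walls are w.h.p. not reached, and Proposition 8 holds for the original walk.

### Proof of Theorem 1

*Recurrence.* Take $s=0$ and $z=(0,1)$. Any fixed edge is w.h.p. crossed at least $\sigma\sqrt N/2$ times by time $\tau_z$. So almost surely it is crossed infinitely often.

*A limit that does not depend on $\alpha$.* Let $Y_N(t)=N^{-1}X_{\lfloor\sigma N^{3/2}t\rfloor}$. Take points $z_i=(x_i,h_i)$, $1\le i\le q$, with distinct $x_i$. Let $t_1<\dots<t_q$ be the times $\tau_{z_i}/(\sigma N^{3/2})$ in increasing order, and put $t_0=0$. Let $\Delta_i$ be the oscillation of $Y_N$ on $[t_{i-1},t_i]$.

Up to rounding, the points are visited in the order $z_1,\dots,z_q$ exactly when $f^N_{\tau_{z_i}}(x_{i+1})<h_{i+1}$ for all $i<q$. In the limit, equality has probability zero. Apply Proposition 8 successively, and then sum over the $q!$ orders. This shows that
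$$\big(t_i,\,Y_N(t_i),\,\Delta_i\big)_{i\le q}\tag{15}$$
converges in law to a limit that does not depend on $\alpha$. The limiting times are distinct, since each step adds positive area.

*Comparison with the bond model.* Fix $T,\epsilon>0$, and consider first the bond model, for which $Y_N$ converges to the true self-repelling motion by [KP].

To the step that crosses edge $x$ for the $j$-th time, assign the rectangle
$$\Big[\frac xN,\frac{x+1}N\Big)\times\Big(\frac{j-1}{\sigma\sqrt N},\frac j{\sigma\sqrt N}\Big].$$
These rectangles are disjoint and have area $1/(\sigma N^{3/2})$. The time $\tau_z$ is the step whose rectangle contains $z$.

By Proposition 8 with $s=0$ and $h$ large, the rectangles used up to rescaled time $T+2$ lie in a fixed box with probability as close to one as we wish. Choose the $z_i$ independently and uniformly in this box. For large $q$, the times $t_i$ then form an arbitrarily fine net of $[0,T+2]$, with probability as close to one as we wish.

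The true self-repelling motion is continuous. We can therefore choose the box and $q$ so that, for all large $N$, with probability at least $1-\epsilon$,
$$t_q\ge T+1,\qquad\text{and}\qquad\Delta_i\le\epsilon/2\ \text{ whenever }t_{i-1}<T+1.$$
This is a closed condition on (15). By the portmanteau theorem, for every $\alpha$ satisfying (1), the open condition
$$t_q>T,\qquad\text{and}\qquad\Delta_i<\epsilon\ \text{ whenever }t_{i-1}\le T$$
has probability at least $1-2\epsilon$ for large $N$.

On this event $Y_N$ is within $\epsilon$, on $[0,T]$, of the linear interpolation of the points $(t_i,Y_N(t_i))$. That interpolation has the same limit law for $\alpha$ as for the bond model. Since $T$ and $\epsilon$ are arbitrary, $Y_N$ converges to the true self-repelling motion. Taking $N=(n/\sigma)^{2/3}$ completes the proof. ∎
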